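\documentclass[11pt]{article}
\usepackage{amsmath, amssymb}

\title{Semiample line bundles under specialization,
and Nagata's sixteen points over the rational numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\C{\mathbf{C}}
\def\P{\mathbf{P}}
\def\F{\mathbf{F}}
\def\Pic{\operatorname{Pic}}
\def\Spec{\operatorname{Spec}}
\def\red{\mathrm{red}}
\def\arrow{\rightarrow}
\def\qed{\ QED }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\maketitle

Suppose that a line bundle on a projective family is semiample on the
fiber over every closed point. Must it be semiample on the generic
fiber? Put another way, when a line bundle fails to be semiample for
transcendental values of some parameters, does it also fail for some
algebraic values?

Over an uncountable field the answer is yes, by a countability argument.
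Over $\overline{\F}_p$ it is no, as the line bundles of degree zero on an
elliptic curve show. For this reason the criterion of Cascini and Tanaka
for relative semiampleness has to involve the non-closed fibers
\cite{CT}. The difficulty lies with fields such as $\Q$ and
$\overline{\Q}$. There, for numerically trivial line bundles on smooth
varieties, the answer is yes by N\'eron's specialization theorem
\cite{Neron}. But in general semiampleness is the existence of a
fibration, and there is no algebraic group in which it becomes a torsion
condition.

The same difficulty appears in recent work of Lee and Nagaoka on a
question of Choi, Li and Zhou \cite{LN}. They give a family of surfaces
over $\overline{\F}_p$, with constant nef cone, whose closed fibers are
all Mori dream spaces while the geometric generic fiber is not. What fails
is the semiampleness of a nef line bundle. Their positive result assumes
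that the good fibers are not contained in a countable union of proper
closed subsets, and so it says nothing over a countable field.

In this paper we settle the problem on semiampleness over every field of
characteristic zero. The fibers may be singular, reducible or non-reduced.
We write line bundles additively.

\begin{theorem}
\label{main}
Let $X\arrow T$ be a projective morphism of schemes of finite type over a
field of characteristic zero. Let $L$ be a line bundle on $X$ which is
semiample on the fiber over every closed point. Then there is an $m>0$
such that $mL$ is basepoint-free on every fiber, closed or not.
\end{theorem}

This follows from a local statement over the field $\C_p$, the completion
of $\overline{\Q}_p$. The analogous statement over $\C$ is false, because
torsion points are dense in a complex elliptic curve.

\begin{theorem}
\label{local}
Let $X\arrow T$ be a projective morphism of schemes of finite type over
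$\C_p$. Let $L$ be a line bundle on $X$ which is semiample on the fiber
over $t_0\in T(\C_p)$. Then there are a $p$-adic neighborhood $\Omega$ of
$t_0$ and an $m>0$ with the following property. For every $t\in\Omega$,
the line bundle $L_t$ is nef, and if $L_t$ is semiample then $mL_t$ is
basepoint-free.
\end{theorem}

The use of $p$-adically close fibers to prove a specialization theorem is
due to Maulik and Poonen, who treated N\'eron-Severi groups \cite{MP}.
Their argument is cohomological. Ours resembles Reeb stability for
foliations. If $L_t$ is semiample and $t$ is close to $t_0$, then each fiber
of the map given by $L_t$ lies in a thin tube around a fiber of the map
given by $L_{t_0}$. Over $\C$ it could wind around the tube many times.
Over $\C_p$ a lemma of Ax rules that out, and so the fibers have bounded
degree. The Hilbert scheme then produces a fibration on an open part of
the generic fiber, and Noetherian induction deals with the rest.

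One consequence is that the example of Lee and Nagaoka over
$\overline{\F}_p$ has no counterpart in characteristic zero (Corollary
\ref{dream}). Another concerns the lemma on plane curves behind Nagata's
solution of Hilbert's fourteenth problem \cite{Nagata}. Nagata proved it
for 16 generic points. Steinberg obtained counterexamples to Hilbert's
problem over $\Q$ by using points on a cubic instead \cite{Steinberg}, and
the recent proof of Nagata's conjecture is again for very general points
\cite{OpenAI}. We show that the original lemma holds for some rational
points.

\begin{theorem}
\label{sixteen}
There are 16 points in $\P^2(\Q)$ such that, for every $m>0$, a plane
curve with multiplicity at least $m$ at each of them has degree greater
than $4m$.
\end{theorem}

Two questions are left open. We do not know whether Theorem \ref{main}
holds over $\F_p(u)$, and we do not know whether the condition on the cone
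of curves in Corollary \ref{dream} is automatic.

\section{Approximate linear systems}
\label{approx}

Sections of $L$ on one fiber need not extend to nearby fibers. This
section introduces a substitute which does extend, and which gives a map
to projective space modulo $p^3$.

Put $K=\C_p$, with valuation ring $R$ and residue field $\widetilde{K}$.
Let $L$ and $B$ be line bundles on a projective scheme $Y$ over $K$. An
{\it approximate system }for $(L,B)$ consists of sections $y_0,\ldots,y_n$
which generate $B$ and sections $\sigma_{ij}$ ($0\leq i\leq N$,
$0\leq j\leq n$) which generate $L+B$, such that
\begin{equation}
\label{close}
|\sigma_{ij}y_l-\sigma_{il}y_j|\leq
|p|^3\,\max_{a,b}|\sigma_{ab}|\,\max_b|y_b|
\end{equation}
at every $K$-point of $Y$, for all $i,j,l$. An approximate system
restricts to one on any closed subscheme.

The sections give a morphism from $Y$ to $P=\P^{(N+1)(n+1)-1}\times\P^n$,
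and $L$ is the pullback of $O(1,-1)$. Let $Q\subset P$ be the subscheme
defined over $\Z$ by the equations $\sigma_{ij}y_l=\sigma_{il}y_j$. The
substitution $\sigma_{ij}=s_iy_j$ identifies $Q$ with $\P^N\times\P^n$, and
$O(1,-1)|_Q$ with the pullback of $O(1)$ from $\P^N$. Condition
(\ref{close}) says that each $K$-point of $Y$ gives an $R$-point of $P$
which lies in $Q$ modulo $p^3$. Projecting to $\P^N$, we get a map of sets
$$r:Y(K)\arrow \P^N(R/p^3).$$

\begin{lemma}
\label{nearby}
Let $X\arrow T$ be a projective morphism with $T$ affine of finite type
over $K$, and let $t_0\in T(K)$. Let $L$ and $B$ be line bundles on $X$.
Suppose that $s_0,\ldots,s_N$ generate $L_{t_0}$, that $y_0,\ldots,y_n$
generate $B$, and that $\sigma_{ij}\in H^0(X,L+B)$ restricts to $s_iy_j$ on
$X_{t_0}$. Then the $y_j$ and $\sigma_{ij}$ form an approximate system on
$X_t$ for all $t$ in a $p$-adic neighborhood of $t_0$.
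\end{lemma}

{\bf Proof. }The common zero locus of the $\sigma_{ij}$ misses $X_{t_0}$,
so after shrinking $T$ it is empty. Let $I\subset O(T)[\sigma,y]$ be the
bihomogeneous ideal of the image of $X$ in $P\times T$, and let
$u_1,u_2,\ldots$ generate the ideal of $t_0$. Each form
$q=\sigma_{ij}y_l-\sigma_{il}y_j$ vanishes wherever $I$ and the $u_a$ do. By
the Nullstellensatz, $q^M\equiv\sum u_aG_a\pmod I$ for some $M$ and some
polynomials $G_a$. Evaluate this at a point of $X_t$, in coordinates with
$\max|\sigma_{ab}|=\max|y_b|=1$. The coefficients of the $G_a$ are bounded
near $t_0$, so $|q|^M\leq C\max|u_a(t)|$ for a constant $C$. \qed

We also need the following standard fact.

\begin{lemma}
\label{nil}
Let $F$ be a projective scheme over a field of characteristic zero. A
torsion line bundle on $F$ which is trivial on $F_{\red}$ is trivial.
\end{lemma}

{\bf Proof. }We can take the field to be algebraically closed. The units
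of the Artin ring $H^0(F,O)$ then form a divisible group, so the
$d$-torsion of $\Pic(F)$ is the \'etale cohomology group $H^1(F,\mu_d)$.
That group depends only on $F_{\red}$. \qed

\begin{lemma}
\label{tube}
Suppose that $(L,B)$ has an approximate system on $Y$. Let $F$ be a
connected closed subscheme of $Y$.

(1) $L$ is nef.

(2) If $L$ is numerically trivial on $F$, then $r$ is constant on $F(K)$.

(3) If $L$ is torsion on $F$, then it is trivial on $F$.
\end{lemma}

{\bf Proof. }Let $C\arrow Y$ be a morphism from a smooth connected
projective curve. By semistable reduction \cite{Temkin}, $C$ has a
projective flat model $\mathcal{C}$ over $R$, with reduced connected
special fiber, such that $C\arrow P_K$ extends to $\mathcal{C}\arrow P_R$.
Let $\mathcal{L}$ be the pullback of $O(1,-1)$ to $\mathcal{C}$, and put
$\mathcal{C}_3=\mathcal{C}\otimes R/p^3$. Since the special fiber is
reduced and connected, $H^0(\mathcal{C}_3,O)=R/p^3$.

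A nonzero section of a line bundle on $\mathcal{C}$ is a constant times a
section which is nonzero on the special fiber. As that fiber is reduced,
the latter section is a unit at some $R$-point. So (\ref{close}) implies
that the sections $\sigma_{ij}y_l-\sigma_{il}y_j$ are divisible by $p^3$ on
$\mathcal{C}$. Thus $\mathcal{C}_3$ maps into $Q$. We get a morphism
$\varphi:\mathcal{C}_3\arrow\P^N$ which induces $r$, with
$\varphi^*O(1)=\mathcal{L}|_{\mathcal{C}_3}$.

The degree of $L$ on $C$ can be computed on the special fiber, so it is
nonnegative. This proves (1). If the degree is zero, then $\varphi$
contracts the special fiber and hence lands in an affine chart. Then
$\varphi$ is given by global functions on $\mathcal{C}_3$, which are
constant. Any two points of $F$ are joined by a chain of curves, and (2)
follows.

For (3), we lift $r$ to the total space of $L^*$. For a nonzero vector $e$
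in a fiber of $L^*$, put $\|e\|=\max|e\sigma_{ij}|/\max|y_j|$. If
$\|e\|=1$, choose $j$ with $|y_j|$ maximal and put
$$r'(e)=(e\sigma_{0j}/y_j,\ldots,e\sigma_{Nj}/y_j)\in (R/p^3)^{N+1}.$$
By (\ref{close}), this vector is independent of $j$ and one of its entries
is a unit.

Suppose that $e$ is a nowhere vanishing section of $L^*$ on a curve $C$ as
above. Some constant multiple of $e$ is a section of $\mathcal{L}^*$ which
is nonzero on the special fiber. We have seen that $\mathcal{L}$ is trivial
there, so this section generates $\mathcal{L}^*$. Therefore $\|e\|$ is
constant on $C(K)$. If the constant is 1, then $r'(e)$ is given by global
functions on $\mathcal{C}_3$, and so it is constant too.

By Lemma \ref{nil}, we can assume that $F$ is reduced. Let $d$ be the order
of $L|_F$. A trivialization of $dL$ defines the cyclic cover
$F'=\{e\in L^*|_F:e^d=1\}$, which is projective and connected. By the
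previous paragraph $\|e\|$ is constant on $F'$, and we can scale the
trivialization to make it 1. Then $r'$ is constant on $F'$. For a
primitive $d$th root of unity $\zeta$ we have $r'(\zeta e)=\zeta r'(e)$,
so $\zeta\equiv 1\pmod{p^3}$. Hence $\zeta=1$. \qed

\section{Ax's lemma, and the degree of the fibers}
\label{degree}

We now bound the fibers of the map defined by a semiample line bundle with
an approximate system. Three results on valued fields are needed. We write
$\widetilde{E}$ for the residue field of a valued field $E$.

The first is Ax's lemma \cite{Ax}. Let $E$ be a field of characteristic
zero, complete for a nonarchimedean absolute value with $|p|<1$. If
$\alpha$ is algebraic over $E$ and all its conjugates are within distance
$\epsilon$ of $\alpha$, then there is a $b\in E$ with
$$|\alpha-b|\leq \epsilon\,|p|^{-p/(p-1)^2}\leq\epsilon\,|p|^{-2}.$$

The second is the stability theorem of Grauert and Remmert, in the form
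given by Kuhlmann \cite{Kuhlmann}. Let $E_0$ be a finitely generated valued
extension of $K$ such that $\widetilde{E}_0/\widetilde{K}$ and $E_0/K$ have
the same transcendence degree. Then every finite extension $E$ of $E_0$
satisfies
$$[E:E_0]=\sum_w [\widetilde{E}_w:\widetilde{E}_0],$$
where $w$ runs over the extensions of the valuation to $E$. There are no
ramification indices, because all the value groups equal the divisible
group $|K^*|$.

The third is Robinson's theorem \cite{Robinson}. A first-order statement
in the language of valued fields, with parameters in $K$, holds in $K$ if
and only if it holds in any given algebraically closed valued extension of
$K$.

\begin{lemma}
\label{ax}
Suppose that $(L,B)$ has an approximate system on a projective variety
$\Sigma$ of dimension $\nu$ over $K$, and that $L^{\nu}\cdot\Sigma>0$. Let
$g:\Sigma\arrow W$ be a generically finite morphism onto a variety, such
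that $r$ is constant on each fiber of $g$. Then
$$\deg g\leq (L+B)^{\nu}\cdot\Sigma.$$
\end{lemma}

{\bf Proof. }Put $E=K(\Sigma)$, $E_0=K(W)$ and $d=\deg g$. Take the closure
in $P_R$ of the image of $\Sigma$. It is flat over $R$. Its special fiber
has dimension $\nu$, is supported in $Q$, and has positive degree with
respect to $O(1,-1)$. So some $\nu$-dimensional component $\Gamma$ of the
special fiber maps generically finitely to $\P^N$. Choose a valuation $v$
of $E$ which extends that of $K$ and is centered at the generic point of
$\Gamma$. Its residue field has transcendence degree $\nu$. By Abhyankar's
inequality, its value group is $|K^*|$.

Let $\widehat{E}_0$ be the completion of $E_0$ at $v$, and let $\Lambda$
be an algebraic closure of $\widehat{E}_0$. The $E_0$-embeddings
$\tau_1,\ldots,\tau_d$ of $E$ in $\Lambda$ give points $x_1,\ldots,x_d$ of
$\Sigma(\Lambda)$ which lie in one fiber of $g$. We can assume that $\tau_1$
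induces $v$. By Robinson's theorem, condition (\ref{close}) and the
constancy of $r$ on fibers remain true for $\Lambda$-points. So
$r(x_1)=\cdots=r(x_d)$.

Choose $c_j\in R$ such that $|\sum c_jy_j|=\max|y_j|$ at all the points
$x_a$, and put $\sigma_i=\sum_j c_j\sigma_{ij}$. Then $r(x_a)$ is the
reduction of $[\sigma_0(x_a):\cdots:\sigma_N(x_a)]$ modulo $p^3$. By the
choice of $\Gamma$, we can renumber so that $|\sigma_0|$ is maximal at
$x_1$ and the functions $z_i=\sigma_i/\sigma_0$, $1\leq i\leq\nu$, have
algebraically independent residues at $v$. We have
$$|\tau_a z_i-\tau_1z_i|\leq |p|^3$$
for all $a$ and $i$. The conjugates of $\tau_1z_i$ over $\widehat{E}_0$ are
among the $\tau_az_i$. So Ax's lemma gives $b_i\in\widehat{E}_0$ with
$|\tau_az_i-b_i|<1$ for all $a$.

Every extension $w$ of $v|_{E_0}$ to $E$ is induced by some $\tau_a$.
Therefore the residue of $z_i$ in $\widetilde{E}_w$ is the residue of
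$b_i$, which lies in $\widetilde{E}_0$. These residues are algebraically
independent. It follows that $w$ restricts to the Gauss valuation on
$K(z)=K(z_1,\ldots,z_{\nu})$, and that
$\widetilde{K}(\widetilde{z})\subset\widetilde{E}_0$ inside
$\widetilde{E}_w$. Apply the stability theorem over $E_0$ and over $K(z)$:
$$d=\sum_w[\widetilde{E}_w:\widetilde{E}_0]\leq
\sum_w[\widetilde{E}_w:\widetilde{K}(\widetilde{z})]\leq [E:K(z)].$$
The last number is the degree of the rational map
$\Sigma\dashrightarrow\P^{\nu}$ given by $\nu+1$ sections of the
basepoint-free line bundle $L+B$. So it is at most
$(L+B)^{\nu}\cdot\Sigma$. \qed

For a semiample line bundle $L$ on a projective scheme $Y$, the {\it
fibration }of $L$ is the morphism $g:Y\arrow W$ with $g_*O_Y=O_W$ such
that a multiple of $L$ is pulled back from an ample line bundle on $W$.
The {\it degree }of a closed set will mean the sum of the degrees of all
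its irreducible components with respect to $B$.

\begin{corollary}
\label{bounded}
Suppose that $(L,B)$ has an approximate system on $Y$, with $B$ very ample
and $L$ semiample. Let $Y_i$ be the irreducible components of $Y$, with
the reduced structure, and let $g:Y\arrow W$ be the fibration of $L$. Then
the fibers of $g$ over a dense open subset of $W$ have degree at most
$\sum_i (L+B)^{\dim Y_i}\cdot Y_i$.
\end{corollary}

{\bf Proof. }Let $d=\dim Y_i$ and $\nu=\dim g(Y_i)$. It is enough to show
that a general fiber of $Y_i\arrow g(Y_i)$ has degree at most
$(L+B)^{\nu}\cdot B^{d-\nu}\cdot Y_i$, since $L$ is nef. This is clear if
$\nu=0$. Otherwise, cut $Y_i$ by $d-\nu$ general members of $|B|$. By
Bertini's theorem the result is a variety $\Sigma$. It maps onto $g(Y_i)$,
with degree equal to the degree of a general fiber, and
$L^{\nu}\cdot\Sigma>0$. The fibers of $g$ in $Y$ are connected, so $r$ is
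constant on them by Lemma \ref{tube}. Now apply Lemma \ref{ax} to
$\Sigma$. \qed

\section{From closed fibers to the generic fiber}
\label{generic}

This section and the next are purely algebraic. Here we show that
fibrations with bounded fibers, on a dense set of members of a family, give
a fibration on an open subset of the generic member.

\begin{lemma}
\label{spread}
Let $T$ be a variety over an algebraically closed field $k$ of
characteristic zero, with generic point $\eta$. Let $X\arrow T$ be a
surjective projective morphism, $L$ a line bundle, and $B$ a relatively
very ample line bundle. Suppose that there are a number $\delta$ and a
Zariski dense set $S\subset T(k)$ such that for $t\in S$:

(a) $L_t$ is semiample, with fibration $g_t:X_t\arrow W_t$;

(b) the fibers of $g_t$ over a dense open subset of $W_t$ have degree at
most $\delta$;

(c) $L$ is trivial on every closed subscheme supported on a fiber of $g_t$.

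\noindent Then there are a nonempty open set $U\subset X_{\eta}$, a proper
morphism $c$ from $U$ to an affine space over $k(T)$, and an integer
$\nu\geq\dim c(U)$, with the following properties. The line bundle $L|_U$
is torsion, and every irreducible component $Y$ of $X_{\eta}$ which meets
$U$ has $\dim Y\geq\nu$ and $L^{\nu}\cdot B^{\dim Y-\nu}\cdot Y>0$.
\end{lemma}

{\bf Proof. }Let $X_i$ be the irreducible components of $X$, with the
reduced structure. Let $\mathcal{N}$ be the nilradical of $O_X$, and put
$\mathcal{G}_j=\mathcal{N}^j/\mathcal{N}^{j+1}$ for $j\geq 0$. After
shrinking $T$, we can assume that $T$ is smooth, that the $X_i$ and
$\mathcal{G}_j$ are flat over $T$, that $X_{\red}$ has reduced fibers, and
that each irreducible component of $(X_i)_t$ is an irreducible component
of $X_t$.

For $t\in S$, choose an irreducible affine open set $W'\subset W_t$ such
that $V_t=W'_{\red}$ is smooth. By formal smoothness there is a retraction
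$W'\arrow V_t$, and it is finite. Put $U_t=g_t^{-1}(W')$. We get a proper
morphism $h_t:U_t\arrow V_t$ with connected fibers. Shrink $V_t$ so that
the sheaves $\mathcal{G}_j|_{U_t}$ are flat over $V_t$, and so that
$(U_t)_{\red}\arrow V_t$ has reduced fibers of degree at most $\delta$.
Then $h_t$ is flat. For each scheme-theoretic fiber $F$ of $h_t$, the
sheaf $O_F$ has a filtration with quotients
$\mathcal{G}_j\otimes O_{F_{\red}}$. Reduced subschemes of bounded degree
form a bounded family \cite[Lemme 2.4]{FGA}. So the schemes $F$, for all
$t\in S$, have only finitely many Hilbert polynomials. Let $\mathcal{H}$ be
the corresponding part of the Hilbert scheme of $X$ over $T$. It is of
finite type.

Let $\mathcal{A}\subset\mathcal{H}$ be the constructible set of
geometrically connected subschemes on which $L$ is trivial. Let
$\mathcal{A}'$ consist of those members $F$ of $\mathcal{A}$ whose support
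contains every member of $\mathcal{A}$ that meets $F$ (in the same
geometric fiber over $T$). It is constructible by Chevalley's theorem. Two
members of $\mathcal{A}'$ have equal or disjoint supports. The fibers of
$h_t$ belong to $\mathcal{A}'$, by (c) and because $g_t$ contracts every
member of $\mathcal{A}$.

Partition $\mathcal{A}'$ into finitely many smooth locally closed
subvarieties $\mathcal{H}_a$. Shrink $T$ so that they are all smooth over
$T$, and fix a point $t$ of $S$ in what remains. The morphism
$V_t\arrow\mathcal{H}$ is injective. So, after shrinking $V_t$, it is an
embedding into the fiber $(\mathcal{H}_a)_t$ for some $a$. Pick a closed
point $v\in V_t$, and lift local equations for $V_t$ at $v$ from
$(\mathcal{H}_a)_t$ to $\mathcal{H}_a$. This gives a locally closed
subvariety $V\subset\mathcal{H}_a$ which is smooth over $T$ of relative
dimension $\nu=\dim V_t$, and whose fiber over $t$ is a neighborhood of $v$
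in $V_t$.

Let $h:\mathcal{F}\arrow V$ be the universal family, with its map
$\rho:\mathcal{F}\arrow X$. The scheme $\mathcal{F}$ is flat over $T$, and
over $t$ the map $\rho$ is an open immersion. Hence $\rho$ is \'etale along
$h^{-1}(v)$ \cite[17.8.2]{EGA}. Since $h$ is proper, we can shrink $V$ so
that $\rho$ is \'etale everywhere, and so that its image misses every $X_i$
which misses $h^{-1}(v)$. If $X_i$ meets $h^{-1}(v)$, then some component
of $(X_i)_t$ dominates $V_t$, because $h_t$ is flat. So
$$L^{\nu}\cdot B^{d_i-\nu}\cdot (X_i)_t>0,$$
where $d_i\geq\nu$ is the relative dimension of $X_i$. By flatness the
same inequality holds over $\eta$.

Now restrict everything to $\eta$, keeping the notation. Shrink $V$ so that
it is affine and $\rho^*L$ is trivial. It remains to pass from the \'etale
chart $\rho$ to an open set.

The number of geometric points in a fiber of the separated \'etale map
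$\rho$ is maximal on an open set $U_1$, and $\rho$ is finite over $U_1$
\cite[18.2.8, 18.2.9]{EGA}. The members of $V$ have equal or disjoint
supports, so this number is constant along each member. Hence
$\rho^{-1}(U_1)=h^{-1}(V_1)$ for a nonempty open set $V_1\subset V$. Choose
a nonzero function $f$ on $V$ with $V_f\subset V_1$. Let $U\subset U_1$ be
the set where the norm of $h^*f$ is invertible. It is nonempty, since
$h^*f$ is invertible at all generic points of $\mathcal{F}$. Taking norms
also shows that $L|_U$ is torsion.

The scheme $\rho^{-1}(U)$ is the nonvanishing locus of a function on
$h^{-1}(V_f)$. So it is a union of fibers of $h$, and it has a proper map
$(f_1,\ldots,f_l)$ to an affine space $A^l$. Let $c:U\arrow A^M$ be given
by the coefficients of the characteristic polynomials of the $f_i$ with
respect to $\rho$. The proper map
$(f_1,\ldots,f_l,c\rho):\rho^{-1}(U)\arrow A^l\times A^M$ lands in a closed
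subscheme which is finite over $A^M$. Therefore $c\rho$ is proper, and so
$c$ is proper. Finally, $c\rho$ contracts the fibers of $h$, which gives
$\dim c(U)\leq\nu$. \qed

\section{A criterion for semiampleness}
\label{criterion}

The next theorem turns a fibration on an open set into semiampleness. For
nef and big line bundles, the reduction to a closed subscheme goes back to
Keel \cite{Keel} and Birkar \cite{Birkar}. The use of flattening to descend
a nef line bundle is Kawamata's \cite{Kawamata}.

\begin{theorem}
\label{glue}
Let $X$ be a projective scheme over a field of characteristic zero, $B$ an
ample line bundle, and $L$ a nef line bundle. Suppose that $L$ is semiample
on every closed subscheme whose support is not all of $X$. Suppose also
that there are a nonempty open set $U$, a proper morphism $c$ from $U$ to
an affine space, and an integer $\nu\geq\dim c(U)$ such that $L|_U$ is
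torsion and every irreducible component $Y$ which meets $U$ has
$\dim Y\geq \nu$ and $L^{\nu}\cdot B^{\dim Y-\nu}\cdot Y>0$. Then $L$ is
semiample.
\end{theorem}

{\bf Proof. }We first descend $L$ to the base of a fibration on a
modification of $X$. By Noether normalization, there is a proper surjective
morphism $U\arrow A^e$ with $e\leq\nu$. Replace $A^e$ by a dense open subset
$V$, and $U$ by its inverse image, so that each reduced irreducible
component of $U$ is flat over $V$. By Raynaud and Gruson
\cite[Th\'eor\`eme 5.2.2]{RG}, there is a projective variety $Z$ containing
$V$ as an open set such that the closures of these components in
$X\times Z$ are flat over $Z$. Let $X'$ be the scheme-theoretic closure of
$U$ in $X\times Z$, with projections $\mu:X'\arrow X$ and $h:X'\arrow Z$.
Since $U\arrow V$ is proper, we have $\mu^{-1}(U)=U=h^{-1}(V)$.

Let $Y'$ be a reduced irreducible component of $X'$. Its fibers $Y'_z$ all
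have the same pure dimension $d$. If $d>0$, then
$L\cdot B^{d-1}\cdot Y'_z$ is zero for $z\in V$, and so for all $z$ by
flatness. As $L$ is nef, it is numerically trivial on $Y'_z$. Thus $\mu^*L$
is numerically trivial on every fiber of $h$.

Let $z$ be a closed point of $Z-V$. Each infinitesimal thickening of the
fiber $h^{-1}(z)$ maps to a closed subscheme of $X$ which is disjoint from
$U$. So $\mu^*L$ is semiample on it, and therefore torsion. By Lemma
\ref{nil}, one multiple of $\mu^*L$ is trivial on all the thickenings. The
spaces of sections on the thickenings have finite dimension, and so their
images in the space of sections on $h^{-1}(z)$ stabilize. The theorem on
formal functions then shows that this multiple is trivial over a
neighborhood of $z$. Let
$$X'\xrightarrow{\ g\ }W\arrow Z$$
be the Stein factorization of $h$. After replacing $L$ by a multiple, we
have $\mu^*L=g^*N$ for a nef line bundle $N$ on $W$.

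Next we construct a section of $L$. The assumption on intersection numbers
and the projection formula give $\dim W=\nu$ and
$N^{\nu}\cdot W_{\red}>0$. Choose an ample effective Cartier divisor on $Z$
whose support contains $Z-V$. Its pullback is an ample line bundle $H$ on
$W$ with a section $\tau$ that vanishes on no irreducible component. Since
$N$ is nef, every coherent sheaf $\mathcal{E}$ on $W$ has
$h^i(\mathcal{E}(aN))=O(a^{\nu-1})$ for $i>0$ \cite[Theorem 1.4.40]{Laz}.
Apply Riemann-Roch to $O_W(-H)$ and to the nilradical twisted by $-H$. The
difference shows that $aN-H$ has a non-nilpotent section for large $a$.
Multiplying it by $\tau$ gives a non-nilpotent section $u$ of $aN$.

Let $I$ be the ideal sheaf of $X-U$, and put $\mathcal{O}'=\mu_*O_{X'}$. The
identification $\mathcal{O}'|_U=O_U$ extends to a map
$I^b\mathcal{O}'\arrow O_X$ for some $b$, and that map sends
$I^{b+1}\mathcal{O}'$ into $I$. Since $g^*u$ vanishes on the set $X'-U$, a
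power of it lies in $I^{b+1}\mathcal{O}'$. So, after replacing $L$, $N$ and
$u$ by powers, we have sections $s\in H^0(X,L)$ and $u\in H^0(W,N)$ with
$\mu^*s=g^*u$. The set $X_s$ where $s$ is invertible is nonempty and
contained in $U$, and $u$ is divisible by $\tau$.

We claim that for every coherent sheaf $\mathcal{G}$ on $X$ there is a
number $l$ with the following property: for all $n\geq 0$, any class
$\xi\in H^1(X,\mathcal{G}(nL))$ which vanishes on $X_s$ is killed by $s^l$.
Put $\mathcal{G}'=\mu^*\mathcal{G}$, and consider the exact sequence
$$0\arrow H^1(W,(g_*\mathcal{G}')(nN))\arrow H^1(X',\mathcal{G}'(n\mu^*L))
\arrow H^0(W,(R^1g_*\mathcal{G}')(nN)).$$
The image of $\mu^*\xi$ on the right is supported on $\{u=0\}$. Since
$R^1g_*\mathcal{G}'$ is coherent, that image is killed by a power of $u$
independent of $n$. The group on the left is also killed by such a power.
Indeed, multiplication by $u^b$ factors through
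$H^1(W,(g_*\mathcal{G}')(nN+bH))$, and for large $b$ this is zero for all
$n\geq 0$ by Fujita's vanishing theorem \cite[Theorem 1.4.35]{Laz}. So a
fixed power of $s$ takes $\xi$ into the kernel of $\mu^*$. That kernel is
killed by a fixed power of $s$ too. The reason is that $H^1$ of a twist of
$\mu_*\mathcal{G}'$ injects into $H^1$ on $X'$, while
$\mathcal{G}\arrow\mu_*\mathcal{G}'$ is an isomorphism over $X_s$. This
proves the claim.

Finally, let $D_j$ be the zero scheme of $s^j$. For large $j$ the
annihilator $J$ of $s^j$ in $O_X$ is independent of $j$. With
$\mathcal{G}=O_X/J$, we then have exact sequences
$$0\arrow\mathcal{G}((n-j)L)\xrightarrow{\ s^j\ }O_X(nL)\arrow
O_{D_j}(nL)\arrow 0.$$
Fix such a $j$, take $l$ as in the claim, and choose $n\geq j+l$ such that
$nL$ is basepoint-free on $D_{j+l}$. Let $\alpha$ be a section of $nL$ on
$D_{j+l}$. Its coboundary $\xi\in H^1(X,\mathcal{G}((n-j-l)L))$ vanishes on
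$X_s$. The coboundary of $\alpha|_{D_j}$ is $s^l\xi$, which is zero. So
$\alpha|_{D_j}$ extends to $X$. These extensions, together with $s^n$,
generate $nL$. \qed

\section{The specialization theorems, and families of Mori dream spaces}
\label{proofs}

We now put the pieces together. Recall that basepoint-freeness,
semiampleness and nefness are unchanged by extending the base field. Also,
over an integral base, a line bundle is basepoint-free on the generic fiber
if and only if it is basepoint-free on a Zariski dense set of closed
fibers. In that case it is basepoint-free on all fibers over a dense open
set.

{\bf Proof of Theorem \ref{local}. }We can assume that $T$ is affine and
that $L_{t_0}$ is generated by sections $s_i$. Take $B$ sufficiently ample,
and in particular very ample, with generating sections $y_j$. By Serre
vanishing, the products $s_iy_j$ extend to $X$. Lemma \ref{nearby} gives a
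neighborhood $\Omega$ of $t_0$ over which every fiber has an approximate
system. By Lemma \ref{tube}, $L_t$ is nef for $t\in\Omega$. Let $S$ be the
set of $t\in\Omega$ such that $L_t$ is semiample.

Let $T'\subset T$ be a closed subvariety in which $S\cap T'$ is Zariski
dense, and let $\eta$ be its generic point. We show that $L$ is semiample
on $X_{\eta}$. It is nef there, because it is nef on some closed fiber over
$T'$. If it is not semiample, choose a closed subscheme
$Y_{\eta}\subset X_{\eta}$ with minimal support on which $L$ is not
semiample. Let $Y\arrow T'$ be its closure.

For $t\in S\cap T'$, the closed subscheme $Y_t$ of $X_t$ has an approximate
system, and $L$ is semiample on it. The number in Corollary \ref{bounded}
is bounded on the fibers of $Y\arrow T'$, by generic flatness and
Noetherian induction. So hypothesis (b) of Lemma \ref{spread} holds for
$Y\arrow T'$. Hypothesis (c) holds by Lemma \ref{tube}(3) and Lemma
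\ref{nil}. Lemma \ref{spread} and Theorem \ref{glue} now show that $L$ is
semiample on $Y_{\eta}$, a contradiction.

Thus one multiple of $L$ is basepoint-free on all fibers over a dense open
subset of $T'$. Apply this to the irreducible components of the Zariski
closure of $S$, remove the resulting open sets from $S$, and repeat. The
closure gets smaller each time, so the process ends. A common multiple $m$
of the numbers obtained works for all $t\in S$. \qed

Let $k_0$ be an algebraically closed subfield of $\C_p$, and let $T$ be a
variety over $k_0$. We will use that the $k_0$-points in any nonempty
$p$-adic open set $\Omega\subset T(\C_p)$ are Zariski dense. To see this,
pass to a resolution of $T$ and take an \'etale chart defined over $k_0$.
The chart is a local homeomorphism, and $k_0$ is dense in $\C_p$.

{\bf Proof of Theorem \ref{main}. }We can assume that the base field $k$ is
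algebraically closed. By Noetherian induction it is enough to show that $L$
is semiample on the generic fiber when $T$ is a variety. All the data are
defined over a countable algebraically closed subfield $k_0$ of $k$, and
$L_t$ is semiample for $t\in T(k_0)$. Embed $k_0$ in $\C_p$ and apply
Theorem \ref{local} at a point of $T(k_0)$. Then one multiple $mL$ is
basepoint-free on the fibers over the Zariski dense set
$T(k_0)\cap\Omega$, and hence on the generic fiber. \qed

When the base is rational, the specialization can be made without
extending the field.

\begin{corollary}
\label{rational}
Let $X\arrow T$ be a projective morphism over $\Q$, with $T$ a nonempty
open subset of $A^n$. Let $L$ be a line bundle which is not semiample on
the generic fiber. Then for every prime $p$, the set of $t\in T(\Q_p)$ with
$L_t$ semiample is nowhere dense. In particular, $L_t$ fails to be
semiample for a Zariski dense set of $t\in T(\Q)$.
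\end{corollary}

{\bf Proof. }Suppose that the set is dense in some nonempty open subset of
$\Q_p^n$, and apply Theorem \ref{local} at one of its points there. Then one
multiple of $L$ is basepoint-free on a Zariski dense set of fibers, a
contradiction. The last statement holds because $\Q^n$ is dense in
$\Q_p^n$. \qed

Every nef line bundle on a Mori dream space is semiample. In
characteristic zero, a smooth projective surface is a Mori dream space
exactly when it has irregularity zero and its nef cone is spanned by
finitely many semiample line bundles \cite{HK}.

\begin{corollary}
\label{dream}
Let $X\arrow T$ be a smooth projective morphism of varieties over an
algebraically closed field of characteristic zero. Suppose that every
closed fiber is a Mori dream space.

(1) A line bundle on $X$ which is nef on one closed fiber is semiample on
the generic fiber.

(2) If the fibers are surfaces, then the geometric generic fiber is a Mori
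dream space if and only if its closed cone of curves is spanned by finitely
many curves.
\end{corollary}

Both statements fail over $\overline{\F}_p$ for the family of Lee and
Nagaoka \cite{LN}.

{\bf Proof. }Suppose that $L_{t_0}$ is nef, and hence semiample. Choose a
countable algebraically closed field of definition $k_0$ for the data and
for $t_0$, and embed it in $\C_p$. By Theorem \ref{local}, $L_t$ is nef for
$t\in T(k_0)\cap\Omega$. So it is semiample, and so $mL_t$ is
basepoint-free. These points are Zariski dense, which proves (1).

In (2), the condition on the cone is clearly necessary. Suppose that the
cone is spanned by curves $C_1,\ldots,C_l$. Then the nef cone of the
geometric generic fiber is spanned by finitely many divisors
$L_j=\sum a_{ij}C_i$ with integers $a_{ij}\geq 0$. Replace $T$ by a finite
cover of an open subset, so that the $C_i$ extend to flat families of
irreducible curves. On each closed fiber, $L_j$ is an effective divisor
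with nonnegative degree on its own components, and so it is nef. By (1),
each $L_j$ is semiample on the generic fiber. The irregularity is zero
because it is zero on the closed fibers. \qed

\section{Sixteen rational points in the plane}
\label{nagata}

We end by proving Theorem \ref{sixteen}. It asserts that a certain line
bundle has no effective multiple, which is stronger than failure of
semiampleness. A finite group of symmetries closes the gap.

{\bf Proof of Theorem \ref{sixteen}. }Let the symmetric group $S_3$ permute
the coordinates of $\P^2$. To a point $t=(c_1,c_2,c_3,a,b)$ of $A^5$,
associate the union of the orbits of
$$[1:1:1],\quad [1:1:c_1],\quad [1:1:c_2],\quad [1:1:c_3],\quad [1:a:b].$$
Let $T\subset A^5$ be the open set where this gives 16 distinct points. Let
$X\arrow T$ be the family of blow-ups of $\P^2$ at those points, and put
$L=4H-E_1-\cdots-E_{16}$, where $H$ is the class of a line. We have to find
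$t\in T(\Q)$ such that no positive multiple of $L_t$ is effective.

Take $p=5$, and let $i$ be a square root of $-1$ in $\Q_5$. For
$t_0=(-1,i,-i,i,-1)$, the 16 points are the intersection of the quartics
$s_0=x^4-y^4$ and $s_1=y^4-z^4$. So $s_0$ and $s_1$ generate $L_{t_0}$. Put
$B=11H$, and let the $y_j$ be the monomials of degree 11. Any 16 distinct
points impose independent conditions on forms of degree 15. Hence the
products $s_0y_j$ and $s_1y_j$ extend to sections of $L+B$ over an affine
neighborhood of $t_0$, and by averaging we can make the extension
$S_3$-equivariant.

Lemma \ref{nearby} gives a neighborhood $\Omega$ of $t_0$ over which these
sections form an approximate system. The group acts on $s_0,s_1$ and on the
$y_j$ by integer matrices. So the map
$$r:X_t(K)\arrow\P^1(R/p^3)$$
is equivariant for $t\in\Omega$. The 2-dimensional representation of $S_3$
is absolutely irreducible in characteristic 5, so $S_3$ fixes no point of
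the target.

Suppose that $t\in\Omega$ and that $D$ is an effective divisor in $|nL_t|$
with $n>0$. Since $L_t$ is nef and $L_t^2=0$, the line bundle $L_t$ is
numerically trivial on $D$. Let $D_1$ be a connected component of $D$. Then
$D_1^2=D_1\cdot D=0$, and the Hodge index theorem shows that $D_1$ is
linearly equivalent to a positive multiple of $L_t$. By Lemma \ref{tube},
$r$ is constant on $D_1$. Its value is moved by some $\gamma\in S_3$, and so
$\gamma D_1$ is disjoint from $D_1$. These two divisors are linearly
equivalent. Therefore $L_t$ is semiample.

Let $g:X_t\arrow\P^1$ be the fibration of $L_t$. Its fibers have class
$dL_t$, where $d$ is the degree of $g$ on $E_1$. Lemmas \ref{tube} and
\ref{ax} give
$$d\leq (L+B)\cdot E_1=1.$$
So the 16 points are the complete intersection of a pencil of quartics.
The pencil is invariant under $S_3$. No member of it is invariant, because
$r$ is constant on each fiber of $g$. Thus the pencil is a copy of the
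2-dimensional irreducible representation in the space of quartic forms.

That representation occurs with multiplicity 5, and so such pencils are
parametrized by $\P^4$. Each pencil accounts for only finitely many $t$.
Hence the points $t\in\Omega$ for which $L_t$ has an effective multiple lie
in a Zariski closed set of dimension at most 4. Since $t_0\in\Q_5^5$, the
rational points of $\Omega$ are Zariski dense in $A^5$. Any of them outside
that closed set gives the 16 points we want. \qed

\end{document}
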